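\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand\sss{\subsubsection}
\def\CC{\mathbb C}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\PP{\mathbb P}
\def\Gm{\mathbb G_m}\def\Ga{\mathbb G_a}\def\XX{\mathbb X_*(T)}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cL{\mathcal L}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\cR{\mathcal R}\def\cT{\mathcal T}\def\cU{\mathcal U}\def\cV{\mathcal V}
\def\cW{\mathcal W}\def\cX{\mathcal X}\def\cY{\mathcal Y}
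\def\fa{\mathfrak a}\def\fg{\mathfrak g}\def\ft{\mathfrak t}
\def\bU{\mathbf U}\def\bI{\mathbf I}
\def\dG{G^\vee}\def\dT{T^\vee}
\def\Fl{\mathrm{Fl}}\def\Sh{\mathrm{Sh}}\def\muSh{\mu\mathrm{Sh}}
\def\muhom{\mu\mathrm{hom}}\def\Kir{\mathrm{Kir}}\def\Tam{\mathrm{Tam}}
\def\QCoh{\mathrm{QCoh}}\def\Coh{\mathrm{Coh}}\def\Rep{\mathrm{Rep}}
\def\Hom{\mathrm{Hom}}\def\gHom{\underline{\mathrm{Hom}}}
\def\sHom{\mathcal{H}om}\def\Wh{\mathrm{Wh}}\def\IC{\mathrm{IC}}
\def\pr{\mathrm{pr}}\def\hyp{\mathrm{hyp}}\def\Spec{\operatorname{Spec}}
\def\wt{\widetilde}\def\ot{\otimes}\def\bt{\boxtimes}\def\hs{\heartsuit}
\def\la{\lambda}\def\ph{\varphi}

\title{Microsheaves on the affine Springer fiber and the big cell}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\psi=t\psi_1$, where $\psi_1$ is a regular semisimple element of a
complex reductive Lie algebra. We show that the category of all microsheaves
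on the affine Springer fiber of $\psi$ is equivalent to the category of
torus-equivariant quasi-coherent sheaves on the part of the dual Springer
resolution that lies over the big cell. Bezrukavnikov, Boixeda Alvarez,
McBreen and Yun treated coherent sheaves supported on the zero section, and
conjectured a full embedding in general.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bezrukavnikov, Boixeda Alvarez, McBreen and Yun \cite{BBMY} relate
microsheaves on an affine Springer fiber to coherent sheaves on the Springer
resolution of the dual group. Their equivalence is one piece of a wildly
ramified Betti geometric Langlands correspondence on $\PP^1$: it sees the
formal neighborhood of the trivial Stokes data. In this paper we establish
the correspondence over the whole space of Stokes data.

\subsection{Microsheaves on the affine Springer fiber}

\sss{The two sides}
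Let $G$ be a connected reductive group over $\CC$. Let $\psi_1\in\fg$ be
regular semisimple with centralizer $T$, and put $\psi=t\psi_1$. The affine
Springer fiber $\Fl_\psi$ is a conic Lagrangian in a moduli space $M_\psi$
of Higgs bundles on $\PP^1$. We write $\muSh_{\Fl_\psi}(M_\psi)$ for the
category of microsheaves supported on it \cite[\S4.7]{BBMY}, with
coefficients in a field $E$ of characteristic zero. No finiteness is imposed
on supports or microstalks.

Let $\dG$ be the dual group over $E$, and let $\wt\cU\to\cU$ be the Springer
resolution of its unipotent variety, with zero section $\cB^\vee$. Let
$\cW=B^{\vee,-}B^{\vee,+}$ be the big cell. Put $\cW_0=\cW\cap\cU$, and let
$\wt\cW_0$ be its preimage in $\wt\cU$.

By \cite[Theorems 1.1.3 and 1.2.1]{BBMY}, a full subcategory
$\cD_\psi\subset\muSh_{\Fl_\psi}(M_\psi)$, whose objects have compact
support, is equivalent to $D^b\Coh^{\dT}_{\cB^\vee}(\wt\cU)$. Conjecture
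1.4.2 of that paper predicts a full embedding of
$\muSh_{\Fl_\psi}(M_\psi)$ into $\QCoh^{\dT}(\wt\cW_0)$. It also predicts a
compatible action of $\XX$ on microsheaves.

\begin{theorem}[See \S\ref{s:equiv}]\label{th:main}
For every $G$ there is an equivalence
\[
\muSh_{\Fl_\psi}(M_\psi)\simeq\QCoh^{\dT}(\wt\cW_0)
\]
with the following properties.
\begin{enumerate}
\item Tensoring with a character $\la\in\XX$ of $\dT$ corresponds to an
autoequivalence that translates supports and characteristic cycles by
$t^\la$.
\item The subcategory $\cD_\psi$ corresponds to
$D^b\Coh^{\dT}_{\cB^\vee}(\wt\cW_0)$.
\item If $G$ is adjoint, the functor of invariant global sections
corresponds to the microstalk at the Kostant section.
\end{enumerate}
\end{theorem}

The first step replaces microsheaves by sheaves.

\begin{theorem}[See Theorem \ref{th:micro}]
Microlocalization is an equivalence from the Kirillov category of
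\cite{BBMY}, formed with arbitrary sheaves, onto $\muSh(M_\psi)$.
\end{theorem}

\begin{remark}
Theorem \ref{th:main} supplies the conjectured embedding and lattice action,
and shows in addition that the embedding is essentially surjective. The
conjecture also asks that the embedding extend the functor $\Theta$ of
\cite[Theorem 8.3.1]{BBMY}, which is obtained from a formality argument. By
(2), our functor restricts to an equivalence between the same two
categories. We do not compare it further with $\Theta$. That clause is
therefore obtained only up to an autoequivalence of
$D^b\Coh^{\dT}_{\cB^\vee}(\wt\cU)$.
\end{remark}

\subsection{Method and earlier work}

\sss{Outline}
Let $\Wh$ corepresent the microstalk at the Kostant section. We compute its
$\XX$-graded endomorphism algebra $R$. In \S\ref{s:Wh} we construct $\Wh$ by
averaging along the Hitchin flows, and a vanishing theorem on Stein
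manifolds shows that it is perverse. In \S\ref{s:Hecke} the Stokes matrices
of Hecke functors give a map $E[\cW_0]\to R$. In \S\ref{s:fin} we prove
finiteness and torsion-freeness of $R$. In \S\ref{s:equiv} we show that $R$
has rank one, so that $R=E[\cW_0]$ by normality, and deduce the theorem.

\sss{Sources}
Reduction to the endomorphisms of a Whittaker object is the strategy of
\cite{GR}. The relation between Whittaker coefficients and the Kostant
section is due to F\ae rgeman--Raskin \cite{FR} and Nadler--Taylor
\cite{NT}. Our \S\ref{s:Hecke} is a wild version of the spectral action of
Nadler--Yun \cite{NY}. The finiteness argument adapts two ideas from
\cite{AGKRRV}: Beilinson's spectral projector, and the proof that Hecke
eigensheaves have nilpotent singular support. Averaging along Hamiltonian
flows goes back to Tamarkin \cite{Ta} and Chiu \cite{Ch}. Theorem
\ref{th:micro} is close in spirit to the cell decompositions of \cite{BDMN}.

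In semisimple rank one, $\Fl_\psi$ is a nodal curve, and the equivalence is
essentially contained in \cite{BK,GMW}. Jin and Yun \cite{JY} prove a mirror
theorem for a different wild ramification, that of the affine Toda system.

\subsection{Notation and convention}
Until \S\ref{ss:red}, $G$ is adjoint. Put $n=\dim\cB^\vee$ and $r=\dim T$.
Our constructions are defined over $\mathbb Q$ and commute with extension of
coefficients, so we take $E=\CC$ in the proofs.

Sheaves are unbounded complexes in the analytic topology; see \cite{RS} for
the use of \cite{KS} in this setting. We write $\Hom$ for complexes of
morphisms and $\chi$ for the Euler characteristic. Microstalks are taken at
generic points of complex Lagrangians and are normalized to be t-exact for
the perverse t-structure \cite[\S10.3]{KS}.

\section{Kirillov category}

We compare microsheaves with the Kirillov category. We then give a second
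model of that category, in which real Hamiltonian flows and sectors can be
used.

\subsection{Recollections}\label{ss:rec}

\sss{Moduli spaces}
We follow \cite[\S4]{BBMY}. Let $\cY=G[t^{-1}]^1\backslash\Fl$ be the stack
of $G$-bundles on $\PP^1$ with a trivialization at $\infty$ and a Borel
reduction at $0$. The character $\psi$ defines a $\Ga$-torsor
$p:\cX\to\cY$, equivariant for the rotation group $\Gm$. We have
$\cY=\bigcup\cY^i$, with open substacks $\cY^i=S/\bU$. Here $S$ is a smooth
variety of bundles with a deep level structure at $\infty$, and $\bU$ is
unipotent.

The space $M=M_\psi$ is the open part of $T^*(\cX/\Gm)$ where the covector
is nonzero on the fibers of $p$. Let $q:M\to\cY$ be the projection and
$M^i=q^{-1}(\cY^i)$. A point of $M$ is a point of $\cY$ with a Higgs field
$\ph\,dt/t$, where $\ph$ has leading term $t\psi_1$ at $\infty$ and $\ph(0)$
lies in the nilradical of the Borel. The space $M$ is smooth of dimension
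$2n$, and its symplectic form has weight one.

Let $f_j$ be basic invariant polynomials, of degrees $d_j$. The coefficients
of $t^k$ in $f_j(\ph)$, for $0<k<d_j$, form the Hitchin map
$f:M\to\cA=\CC^n$. They have weights $d_j-k>0$. Those of weight one form, up
to a linear change, the moment map of $T$. The Lagrangian
$\Lambda=f^{-1}(0)$ is homeomorphic to $\Fl_\psi$.

\begin{lemma}\label{l:sep}
The algebraic space $M$ is separated.
\end{lemma}
\begin{proof}
Take two points over a discrete valuation ring $D$ with uniformizer $\varpi$,
and an isomorphism $g$ between them over $D[1/\varpi]$. Extend the
trivializations at $\infty$ to the formal disk over $D$ so that both Higgs
fields take values in $\ft$. Then $g\in T(D[[1/t]][1/\varpi])$ and
$g(\infty)=1$. The units of this ring are $\varpi^\ZZ D[[1/t]]^\times$, so
$g$ is integral. Hence $g$ has no pole along the special fiber of $\PP^1_D$,
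and it extends over $D$.
\end{proof}

\sss{Hecke action at $0$}
Let $\cH$ be the affine Hecke category, acting on the right. It contains the
standard, costandard and simple objects $j_{w!},j_{w*},\IC_w$, the Wakimoto
sheaves $J_\mu$, and the central sheaves $Z_V$. Let $\pi$ be the map that
forgets the Borel reduction. We use the following facts from \cite{BBMY}.
\begin{itemize}
\item[(B1)] Without level structure at $0$, the analogue of $M$ is the
discrete set $\{t^\nu\}_{\nu\in\XX}$. There are objects $\delta_\nu$ with a
one-dimensional microstalk at $t^\nu$ and no other (Theorem 6.5.2). Put
$\cF_\nu=\pi^*\delta_\nu$; its singular support is $t^\nu G/B$. The category
$\cD_\psi$ is generated by the $\cF_\nu$ under $\cH$. It is closed under
summands (Proposition 7.6.2).
\item[(B2)] Convolution with $\IC_w$, $\ell(w)\le1$, acts on singular
supports and characteristic cycles through a proper correspondence over
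$\cA$ (proofs of Lemma 7.5.2 and Proposition 8.4.3).
\item[(B3)] The cycles $CC(\cF_\nu\star\cL)$, $\cL\in\cH$, span
$H_{2n}(\Fl_\psi,\ZZ)$ (Theorem 8.4.9(2) and its proof).
\end{itemize}

\subsection{Microlocalization}

Put $\Kir=\Sh(\cX/\Gm)/\Sh(\cY/\Gm)$. Each object has a unique
representative killed by $p_!$, which we call canonical. For a complex
manifold $B$ with a $\Gm$-action we define $\Kir(\cY\times B)$ in the same
way, and $\Kir(B)$ using the trivial torsor.

The sheaf of categories $\muSh$ on $M$ is the sheafification of the
quotients of $\Kir$ by singular support conditions. Its morphism sheaves are
given by $\muhom$; see \cite[\S4]{NS} and \cite[\S3.3]{BBMY}.

\begin{theorem}\label{th:micro}
The functor $\Kir\to\muSh(M)$ is an equivalence. The same holds without
level structure at $0$.
\end{theorem}
\begin{proof}
The two cases have the same proof.

\emph{Charts.} The $G[t^{-1}]$-orbits give strata $i:\cY_\la\to\cY$. Put
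$M_\la=q^{-1}(\cY_\la)$. Since $\fg((t))=\fg[[t]]\oplus t^{-1}\fg[t^{-1}]$,
the orbit $G[[t]]t^\la\bI/\bI$ maps smoothly to $\cY$. The torsor $p$ is
equivariantly trivial on it. The preimage of $\cY_\la$ is the fixed locus
$Gt^\la\bI/\bI$, which covers $\cY_\la$. Thus $\cX$ has charts with
coordinates $(u,v,z)$, in which $p$ forgets $z$ and the stratum is $v=0$.
The weights of $u$, $v$ and $z$ are zero, negative and one. Let $\zeta$ be
dual to $z$.

\emph{Full faithfulness.} Suppose $p_!\cF=0$. We show that
\begin{equation}\label{eq:ff}
p_*\sHom(\cF,\cG)\to q_*\bigl(\muhom(\cF,\cG)|_M\bigr)
\end{equation}
is an isomorphism of sheaves on $\cY/\Gm$. In a chart, its fiber $D$ is the
direct image of $\Gamma_{\{\zeta=0\}}\muhom(\cF,\cG)$. It suffices to prove
that $i^!D=0$ for each stratum.

Write $y=(u,v,z)$. The deformation to the normal cone of the diagonal is
given by $(y,\dot y,\epsilon)\mapsto(y,y+\epsilon\dot y)$. Pull back
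$\sHom(\pr_1^*\cF,\pr_2^!\cG)$ to $\epsilon>0$, and let $\cN$ be its
$*$-extension. Then $\muhom(\cF,\cG)$ is the Fourier--Sato transform of
$\cN_0=\cN|_{\epsilon=0}$. Combine rotation by $a\in\RR_{>0}$ with the map
$(\dot y,\epsilon)\mapsto(a^{-1/2}\dot y,a^{1/2}\epsilon)$. The sheaf $\cN$
is equivariant for this action. The coordinates $z,\dot z,\epsilon$ have
positive weights, and $v,\dot u,\dot v$ have negative weights.

By \cite[\S3.7]{KS}, up to a shift $i^!D$ is obtained from $\cN_0$ by
$!$-restriction to $v=\dot u=\dot v=0$ followed by direct image along
$(z,\dot z)$. This is the hyperbolic localization $\hyp(\cN_0)$ of Lemma
\ref{l:Braden}. The second formula in that lemma gives
$\hyp(\cN_0)=\hyp(\cN)$. The first formula and base change then give, up to
a shift,
\[
i^!D\cong\sHom(p_!i^*\cF,\,p_*i^!\cG)=0 .
\]

\emph{Essential surjectivity.} In a chart, $M_\la$ pulls back to a closed
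subset of $\{v=z=0,\ \zeta=1\}$. The Liouville flow contracts this subset
onto its fixed points, preserving $u$. The direct image of a conic sheaf
from $M_\la$ to $\cY_\la$ is therefore computed by its stalks at the fixed
points. Applying $i^!$ to \eqref{eq:ff} gives:
\begin{itemize}
\item[($*$)] If $i^*\cF=0$ or $i^!\cG=0$, then
$\Gamma_{M_\la}\muhom(\cF,\cG)$ has zero stalks at the fixed points.
\end{itemize}

We argue by induction over finite open unions of strata. Replace $\cY$ by
such a union, let $\cY_\la$ be a closed stratum, and let $j$ be the
inclusion of its complement. Let $\cM$ be a microsheaf. By induction, it
comes from an object $\cF$ outside $M_\la$. Near each fixed point of
$M_\la$ it comes from some $\cG\in\Kir$, by the definition of $\muSh$. So
($*$) shows that $\sHom(j_!\cF,\cM)$ has no sections with support in
$M_\la$. The isomorphism outside $M_\la$ thus extends to a map
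$j_!\cF\to\cM$. Passing to its cone, we may assume that $\cM$ is supported
on $M_\la$.

Now $\cG'=j_*j^*\cG$ is also supported on $M_\la$ near the chosen fixed
point. By ($*$), the stalk of $\muhom(\cG',\cG')$ at that point vanishes.
Hence $\cM\cong i_*i^!\cG$ near the point. By conicity this holds over an
open subset of $\cY_\la$. These local representatives glue, by
\eqref{eq:ff}.
\end{proof}

\subsection{Constructibility}

Let $\cC\subset\Kir$ be the subcategory of objects with singular support in
$\Lambda$. By Theorem \ref{th:micro}, $\cC\simeq\muSh_{\Fl_\psi}(M_\psi)$.

Call an object \emph{weakly constructible} if, over each $\cY^i$, its
canonical representative is locally constant along an algebraic
stratification. If it has coefficients in a Noetherian ring $O$, call it
\emph{$O$-constructible} if moreover, over each $\cY^i$, that representative
is bounded with finitely generated stalks. For $O=E$ we say
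\emph{constructible}. Weakly constructible objects carry the perverse
t-structure. In its heart, $O$-constructibility passes to $O$-linear
subquotients.

\begin{lemma}\label{l:wc}
An object whose singular support lies in a closed algebraic conic Lagrangian
of $M$ is weakly constructible.
\end{lemma}
\begin{proof}
Canonical representatives commute with $i^*$. Over the fixed locus
$Gt^\la\bI/\bI$, the Kirillov category is the category of sheaves on that
locus, compatibly with singular supports \cite[Example 2.1.5]{BBMY}. In the
estimate \cite[Corollary 6.4.4]{KS} for $i^*$, covectors with $\zeta\ne0$
arise only from covectors with $\zeta\ne0$. So the resulting sheaf has
singular support in a complex analytic isotropic cone. It is weakly
constructible by \cite[\S\S8.3--8.5]{KS}.
\end{proof}

Thus $\cC$ has a t-structure, for which the microstalks along the components
of $\Lambda$ are t-exact and jointly conservative.

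\subsection{The real model}\label{ss:real}

For a manifold $S$, Tamarkin's category $\Tam(S)$ is the quotient of
$\Sh(S\times\RR_z)$ by the sheaves with singular support in $\zeta\le0$.
Singular supports lie in $\{\zeta=1\}=T^*S\times\RR$, and we usually project
them to $T^*S$. For an open set $V\subset T^*S$, let $\Tam(S;V)$ be the
quotient by the objects whose singular support misses $V$. For a complex
function $g$, let $e^g$ be the constant sheaf on
$\{z+\operatorname{Re}g\ge0\}$. Tensor products are $!$-convolutions in $z$.

\begin{lemma}\label{l:Tam}
\begin{enumerate}
\item If $B$ is contractible, pullback identifies $\Tam(S;V)$ with the
subcategory of $\Tam(S\times B;V\times T^*B)$ on whose singular supports the
covector along $B$ vanishes.
\item Let $\cF\in\Tam(S\times\RR_x)$. If the covector along $\RR_x$ takes
finitely many values $\xi$ on $SS(\cF)$, then
$\cF=\bigoplus_\xi\cF_\xi\bt e^{\xi x}$.
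\item Let $B$ be a vector space and $\cF\in\Tam(S\times B)$. Each point of
$SS(\pr_!\cF)$ is a limit of projections of points of $SS(\cF)$ whose
covectors along $B$ tend to zero.
\item For an increasing union,
$\Tam(S;\bigcup V_k)=\lim\Tam(S;V_k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For open cones $\Omega,\Omega'$, the K\"unneth formula \cite[\S7]{Zh} says
that the tensor product of the sheaf categories localized to $\Omega$ and
$\Omega'$ is the category localized to $\Omega\times\Omega'$. Applying it to
$\Omega'=T^*B$ and $\Omega'=T^*B\setminus B$ gives (1). In (2), the Fourier
transform \cite{Ta} of $\cF$ is supported over a finite set, hence is a
direct sum. Part (3) is Tamarkin's estimate for non-proper direct images
\cite{Ta,GS}. In (4), the subcategories being killed are closed under limits
and colimits. Both sides are therefore the subcategory generated by their
left orthogonals.
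\end{proof}

Define $\Tam(\cY\times B)$ using the $\RR$-torsor $\cX/i\RR$. The Radon
transform identifies sheaves on $\RR^2$ modulo constant sheaves with
Tamarkin's category on the space of half-planes \cite[Theorem 1.1]{Gao}.
Apply it in the fibers of $\cX/\Gm\to\cY/\Gm$. It identifies
$\Kir(\cY\times B)$ with the $\RR_{>0}$-equivariant objects of
$\Tam(\cY\times B)$. This is compatible with singular supports, microstalks,
pullback, $!$-pushforward and tensor products.

Since $\RR_{>0}$ is contractible, the equivariant objects form a \emph{full}
subcategory. By Lemma \ref{l:Tam}(1), it is defined by the vanishing of the
moment map of rotation on the singular support. The action of $\cH$ on
$\Tam(\cY)$ preserves $\Kir$, and it preserves $\cC$ by (B2). The same lemma
shows that objects of $\cC$ are $T$-monodromic. So the ring
$A=E[\pi_1(T)]=E[\XX]$ acts on the identity functor of $\cC$.

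\section{The Whittaker object}\label{s:Wh}

In this section we construct compact projective objects in the heart
$\cC^\hs$.

\subsection{The Kostant section}

Let $\rho\in\XX$ be half the sum of the positive coroots. Take the bundle
induced from $\cO(\infty)$ by $\rho$, with a Higgs field in Kostant normal
form. Its residue at $0$ is regular nilpotent and determines the Borel
reduction. Its leading term at $\infty$ is a fixed conjugate of $\psi_1$,
and we fix a conjugating element. This gives a $\Gm$-equivariant section
$\kappa:\cA\to M$ of $f$, lying over a single point $y\in\cY$.

The image of $\kappa$ is closed by Lemma \ref{l:sep}. It is Lagrangian,
since $\cA$ has no two-forms of weight one. It meets $\Lambda$ only at
$\kappa(0)$. There $\Lambda$ is smooth and the intersection is transversal.
Let $C_0$ be the component of $\Lambda$ through $\kappa(0)$.

As $\cA$ is contractible, $\kappa(\cA)$ carries a microsheaf with microstalk
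$E$. Let $K\in\Kir$ be the corresponding object. By \eqref{eq:ff}, $i^*K=0$
on the strata not containing $y$. So $K$ is a skyscraper at $y$, extended by
zero. It is constructible and perverse. By Theorem \ref{th:micro} and
transversality, the functor
\[
\omega=\Hom(K[-n],-)
\]
on $\cC$ is the microstalk at $\kappa(0)$. It is t-exact and commutes with
colimits.

\subsection{Hitchin flows}

The Hamiltonian flow of the coefficient of $t^k$ in $f_j(\ph)$ reglues the
bundle over an annulus by $\exp(s\,t^{-k}df_j(\ph))$. These flows are
therefore complete. They define a holomorphic action $s\mapsto\phi_s$ of
$\fa=\cA^*$ on $M$. Let $\Tam^{\rm fl}\subset\Tam(\cY\times\fa)$ be the
subcategory on whose singular supports the covector along $\fa$ equals $-f$.

\begin{prop}\label{p:flow}
Restriction to $0\in\fa$ is an equivalence $\Tam^{\rm fl}\to\Tam(\cY)$. The
singular support of an object is swept out by the flows from that of its
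restriction. If the restriction has rank one along a Lagrangian submanifold,
so does the object.
\end{prop}
\begin{proof}
We may replace $\fa$ by a ball $B$. Write $\cY^i=S/\bU$. The components of
$f$ extend, by the same formula, to commuting $\bU$-invariant functions on
$T^*S$. Let $V_0\subset T^*S$ be the invariant open set on which $\phi_s$ is
defined for all $s\in\overline B$. For $V\subset V_0$ open, put
\[
\Omega_V=\{(\phi_sv,s,\sigma):v\in V,\ (s,\sigma)\in T^*B\}.
\]
We claim that restriction
$\Tam^{\rm fl}(S\times B;\Omega_V)\to\Tam(S;V)$ is an equivalence with the
stated properties.

Suppose first that $V$ is relatively compact in $V_0$. Cutting off the
Hamiltonians, extend $\phi_s|_V$ to a family of compactly supported
Hamiltonian diffeomorphisms. Its quantization \cite[Theorem 3.7 and Remark
3.9]{GKS} is an autoequivalence of $\Tam(S\times B)$ that is the identity
over $s=0$. On singular supports, it carries $V\times T^*B$ to $\Omega_V$
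and the condition $\sigma=0$ to $\sigma=-f$. So the claim follows from Lemma
\ref{l:Tam}(1). By Lemma \ref{l:Tam}(4) it also holds for $V=V_0$.

The flows preserve the level $\psi$ of the moment map of $\bU$. By Lemma
\ref{l:Tam}(1), the objects with singular support in this level are exactly
the $(\bU,\psi)$-equivariant ones. Passing to equivariant objects commutes
with localization to an invariant open set, because the quotient functor has
a fully faithful equivariant adjoint. We obtain the assertion on the stack,
localized to $\{m:\phi_sm\in M^i\text{ for all }s\in\overline B\}$. These
open sets exhaust $M$, and we apply Lemma \ref{l:Tam}(4) once more.
\end{proof}

\begin{prop}\label{p:Wh}
The functor $\omega$ is corepresented by an object $\Wh\in\cC^\hs$. For each
$A$-module $N$, the object $\Wh\ot^L_AN$ lies in $\cC^\hs$.
\end{prop}
\begin{proof}
Let $\mathbb K\in\Tam^{\rm fl}$ extend $K$. It has rank one along the closed
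connected complex Lagrangian submanifold
\[
\{(\phi_s\kappa(a),s,-a)\}\subset M\times T^*\fa .
\]
Give the time of a Hamiltonian of weight $w$ the weight $1-w$. Then this
Lagrangian is conic. So the moment map of rotation is constant on its
Legendrian lift, and it vanishes at $s=0$. Thus
$\mathbb K\in\Kir(\cY\times\fa)$. Restriction to $s=0$ is non-characteristic,
so the microstalks of $\mathbb K[n]$ are in degree zero.

Put $\Wh=\pr_!\mathbb K[n]$. It lies in $\cC$ by Lemma \ref{l:Tam}(3). For
$\cF\in\cC$ we have $\pr^*\cF\in\Tam^{\rm fl}$, and hence
\[
\Hom(\Wh,\cF)=\Hom(\mathbb K,\pr^*\cF)[n]=\Hom(K,\cF)[n]=\omega(\cF).
\]
It follows that $\Wh$, and so $\Wh\ot^L_AN$, lies in $\cC^{\le0}$.

Write $\fa=\ft\oplus\fa'$, where $\ft$ is the part of weight zero. By the
uniqueness in Proposition \ref{p:flow}, $\mathbb K$ is obtained from its
restriction to $\fa'$ by the action of $T$. So it descends to
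$T\times\fa'$. The object $\Wh\ot^L_AN$ is the $!$-pushforward of this
descent, shifted by $[n]$ and tensored with the local system $N$ on $T$. As
$T\times\fa'$ is Stein, Lemma \ref{l:Stein} puts it in $\cC^{\ge0}$.
\end{proof}

\subsection{The antispherical action}\label{ss:AB}

We recall the results of Arkhipov and Bezrukavnikov
\cite[Theorems 1, 2 and 7]{AB}. There is a monoidal functor
$D^b\Coh^{\dG}(\wt\cU)\to\cH$ sending $\cO(\mu)$ to $J_\mu$ and $V\ot\cO$ to
$Z_V$. It sends the tautological automorphism of $V\ot\cO$ to the monodromy.
Through it we write $\cF\star L$ for a coherent complex $L$. Let ${}^f\cP$
be the quotient of $\cH^\hs$ by the $\IC_w$ with $w$ not minimal in $Ww$.
The functor lifts to $D^b(\cH^\hs)$ and induces an equivalence with
$D^b({}^f\cP)$. The images of the $j_{w!}$ and $j_{w*}$ make ${}^f\cP$ a
highest weight category, in which the $Z_V$ are tilting.

We regard the tilting objects $\cT$ as coherent complexes. They generate
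$D^b\Coh^{\dG}(\wt\cU)$ and are stable under $\ot V$. So all morphisms
between them are in degree zero, even after forgetting equivariance. In
particular the Grothendieck dual complexes $\Gamma(\wt\cU,\cT)$ and
$\Gamma(\wt\cU,\cT^\vee)$ are both in degree zero. They are therefore
maximal Cohen--Macaulay, and hence reflexive, on the normal variety $\cU$.

\begin{lemma}\label{l:proj}
The functor $\Wh\star-$ on $D^b(\cH^\hs)$ factors through $D^b({}^f\cP)$.
For tilting $\cT$, the object $P=\Wh\star\cT$ is compact and lies in
$\cC^\hs$, and $\Hom(P,-)$ is t-exact.
\end{lemma}
\begin{proof}
Let $s$ be a finite simple reflection. On the singular support of an object
pulled back from the parahoric level of type $s$, the residue $\ph(0)$ is not
regular. So $\omega$ kills such objects. By adjunction, $\Wh\star\IC_w=0$
when $sw<w$. This proves the first claim.

Convolution with $j_{w!}$ is left t-exact, and its inverse, convolution with
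$j_{w^{-1}*}$, is right t-exact. The remaining claims follow by using both
the standard and the costandard filtration of $\cT$.
\end{proof}

\section{Hecke action and Stokes data}\label{s:Hecke}

We study Hecke modifications at a moving point of
$X=\PP^1\setminus\{0,\infty\}$. Their Stokes data give an action of
functions on $\cW_0$.

\subsection{Microlocal description}

For $V\in\Rep(\dG)$ let $H_V:\Kir\to\Kir(\cY\times X)$ be the Hecke functor.
We also use its relative version on $\Tam(\cY\times I)$, for $I\subset X$
open. This version is monoidal in $V$ and commutes with $\cH$.

Call $(m,x)\in M\times X$ \emph{regular} if $\ph(x)$ is regular semisimple.
Then the centralizer of $\ph$ near $x$ is a torus. A cocharacter $\mu$ of it
defines a modification $m_{\mu,x}\in M$. Put
$\xi_\mu=\pm\langle\mu,\ph(x)/x\rangle$, with a fixed sign that depends only
on conventions. For $m\in\Fl_\psi$, every $x$ is regular, $\xi_\mu$ is the
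constant $\psi(\mu):=\pm\langle\mu,\psi_1\rangle$, and
\begin{equation}\label{eq:mod}
m_{\mu,x}=(1-x/t)^{-\mu}m\in t^\mu T[[t]]\,m .
\end{equation}

\begin{lemma}\label{l:Hecke}
Let $V$ be irreducible and $\cF$ weakly constructible.
\begin{enumerate}
\item The image of $SS(H_V\cF)$ in $\cA$ lies in that of $SS(\cF)$. Over
regular pairs, $SS(H_V\cF)$ consists of points $(m_{\mu,x},x,\xi_\mu)$ with
$m\in SS(\cF)$ and $\mu$ a weight of $V$.
\item Let $m$ be a generic point of a Lagrangian containing $SS(\cF)$, let
$(m,x)$ be regular, and let $\mu$ be an extremal weight. Let $g$ be a generic
holomorphic germ with differential $(m_{\mu,x},x,\xi_\mu)$. The microstalk of
$\cF$ at $m$ is naturally a summand of the stalk of the vanishing cycles
$\phi_g(H_V\cF[1])$. It is the whole stalk if $\xi_{\mu'}\ne\xi_\mu$ for all
other weights $\mu'$.
\end{enumerate}
\end{lemma}
\begin{proof}
This is the calculation of \cite{NY,AGKRRV}. Work in charts with a deep
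level structure at $\infty$. We have $H_V\cF=h_{2*}(h_1^*\cF\ot\IC_V)$ with
$h_2$ proper, and the sheaf in parentheses is locally an external product.
So a point of the Hecke correspondence contributes to the singular support
only if the two Higgs fields agree away from $x$. At a regular pair the
affine Springer fiber is discrete, and this leaves the modifications by the
weights $\mu$ of $V$. The derivative of such a modification with respect to
$x$ is the class of $\mu/(t-x)$, up to sign. Pairing it with the Higgs field
gives $\xi_\mu$. This proves (1).

By proper base change, the stalk in (2) is a direct sum over the
contributing weights. At an extremal weight the kernel is the constant sheaf
on a submanifold. By the above, its conormal bundle is locally the graph of
the family of contact transformations $m\mapsto m_{\mu,x}$. So for generic
$g$, the function $g\circ h_2$ is nondegenerate along the fiber of $h_1$, and
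its critical value $g_1$ is a transversal test function at $m$. By the
Thom--Sebastiani formula the summand is the stalk of $\phi_{g_1}\cF$.
\end{proof}

\subsection{The spectral action}

Let $O=E[\cW_0]$, graded by $\XX$ through conjugation by $\dT$.

\begin{prop}\label{p:Stokes}
There are autoequivalences $\tau_\la$ of $\cC$, forming an action of $\XX$ on
its homotopy category, and a graded ring homomorphism from $O$ to
$\bigoplus_\la\mathrm{Nat}(\mathrm{id},\tau_\la)$. These structures commute
with each other and with $\cH$, and have the following properties.
\begin{enumerate}
\item There are monoidal isomorphisms
$\cF\star Z_V\cong\bigoplus_\la V_\la\ot\tau_\la\cF$, where $V_\la$ is the
weight space. The monodromy acts by the matrix of the tautological element
of $\dG(O)$.
\item For each component $C$ of $\Lambda$, the microstalk of $\tau_\la\cF$ on
$t^\la C$ is isomorphic to that of $\cF$ on $C$. In particular $\tau_\la$ is
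t-exact.
\item For $\cF\in\cC^\hs$, the $O$-module
$\wt\cF=\bigoplus_\la\tau_\la\cF$ satisfies
$H_V\wt\cF\cong\wt\cF\bt_O\cV$. Here $\cV\in\Kir(X)$ is $O$-constructible
and dualizable over $O$, with $O$-constructible dual. The covectors in its
singular support are the $\psi(\mu)$, for the weights $\mu$ of $V$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $\Sigma=\psi(\XX)\subset\CC$. After rotating the coordinate $x$, we may
assume that $\operatorname{Re}$ is injective on $\Sigma$.

\emph{Step 1: morphisms on sectors.} Let $I$ be an open sector, let
$\cF,\cG\in\Kir$, and put $a=c-c'$. On $\cY\times I$ we have
\[
\Hom(\cF\bt e^{cx},\cG\bt e^{c'x})=\Hom(\cF\ot\pr_!e^{ax}[2],\cG).
\]
The stalk of $\pr_!e^{ax}$ at $z$ is
$\Gamma_c(\{x\in I:z+\operatorname{Re}ax\ge0\})$. So this complex is
$\Hom(\cF,\cG)$ if $\operatorname{Re}ax\ge0$ on $I$. It vanishes if
$\operatorname{Re}ax$ is negative on $\overline I\setminus0$, or has exactly
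one zero ray there, lying inside $I$.

\emph{Step 2: splitting.} Let $\cF\in\cC$. By Lemma \ref{l:Hecke}(1), the
covector along $X$ takes finitely many values $c\in\Sigma$ on $SS(H_V\cF)$.
Take an open half-plane whose boundary is close to the real axis. Apply
Lemma \ref{l:Tam}(2) along the lines parallel to the boundary, and then
Lemma \ref{l:Tam}(1) across them. Over the half-plane this gives
\begin{equation}\label{eq:split}
H_V\cF\cong\bigoplus_c\cG_c\bt e^{cx},\qquad\cG_c\in\cC .
\end{equation}
By Step 1, the decompositions on two nearby half-planes agree. So
\eqref{eq:split} holds, uniquely, on sectors $I_\pm$ slightly larger than the
upper and lower half-planes. By uniqueness it is monoidal in $V$ and commutes
with $\cH$.

Take nearby cycles at $x=0$ along $I_+$. They turn $H_V\cF$ into
$\cF\star Z_V$, and the commutation of $H_V$ with $\cH$ into the central
structure of $Z_V$ \cite{Ga1}, \cite[\S6]{NY}. They turn the right side of
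\eqref{eq:split} into $\bigoplus\cG_c$. Hence the monoidal functor
$V\mapsto(-\star Z_V)$ acquires a $\Sigma$-grading that commutes with $\cH$.

By Step 1, the gluing isomorphisms on the two components of $I_+\cap I_-$
are triangular for opposite orders on $\Sigma$. Identify the graded objects
on $I_+$ and $I_-$ using the diagonal part of one of them. The gluing maps
become tensor automorphisms $u_+$ and $b_-$ commuting with $\cH$, with $u_+$
unipotent. The monodromy is $b_-u_+$.

\emph{Step 3: Tannakian formalism.} Form the category with the same objects
as $\cC$ and with morphisms
$\bigoplus_VH^0\Hom(\cF,\cG\star Z_V)\ot V^*$, summed over irreducible $V$.
In it, $\cF\star Z_V=\cF\ot V$. Let $\mathfrak Z$ be the commutative ring of
$\dG$-finite endomorphisms of its identity functor. The central structure of
the $Z_V$ extends the commutativity constraint \cite{Ga2}. So an
endomorphism of $-\star Z_V$ that commutes with $\cH$ is a matrix with entries
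in $\mathfrak Z$. We obtain points $u_+,b_-\in\dG(\mathfrak Z)$, and a
homomorphism $\gamma$ over $\mathfrak Z$ from the torus with character group
$\Sigma$ to $\dG$.

The scheme of such homomorphisms is a disjoint union of $\dG$-orbits, indexed
by $\psi'\in\Hom(\XX,\Sigma)/W$. Suppose that $\psi'$ occurs on a nonzero
object. By both parts of Lemma \ref{l:Hecke}, the sets $\psi'(W\la)$ and
$\psi(W\la)$ have the same convex hull for every $\la$. Comparing support
functions, $\operatorname{Re}(\theta\psi')$ is $W$-conjugate to
$\operatorname{Re}(\theta\psi)$ for every $\theta\in\CC$. One element of $W$
works for two $\RR$-independent values of $\theta$, so $\psi'\in W\psi$.

The centralizer of this homomorphism is $\dT$, and the two orders on
$\Sigma$ define opposite Borel subgroups. So $(\gamma,u_+,b_-)$ is an
equivariant map $\Spec\mathfrak Z\to\dG\times^{\dT}\cW$. Equivariant vector
bundles on $\dG/\dT$ are summands of the bundles $V\ot\cO$. Hence $\Rep(\dT)$
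acts. This defines the $\tau_\la$ and an action of $E[\cW]$ satisfying (1).
That action factors through $O$, since by \S\ref{ss:AB} the monodromy
satisfies the equations of $\cU$.

\emph{Step 4.} Let $\la$ be dominant for $\operatorname{Re}\psi$, and let $V$
have highest weight $\la$. Then $\tau_\la\cF$ is the summand
$\cG_{\psi(\la)}$ in \eqref{eq:split}. So (2) holds for $\la$, by Lemma
\ref{l:Hecke}(2) and \eqref{eq:mod}. These $\la$ generate $\XX$.

For (3), glue two copies of $\bigoplus_\mu V_\mu\ot O\ot e^{\psi(\mu)x}$ on
$I_\pm$ by the tautological matrices $u_+,b_-$, and call the result $\cV$. It
is equivariant under $\RR_{>0}$ and dualizable, and its dual has the same
form. In the complex model it is a sheaf on $(\CC\times X)/\Gm=\CC$ with
finitely many singular points and finite free microstalks. So it is
$O$-constructible. The two sides of (3) agree on $I_\pm$ and have the same
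gluing maps. As $\wt\cF$ is in the heart, Step 1 shows that there are no
negative Ext groups, so no higher compatibility is needed.
\end{proof}

We write
\[
\gHom(\cF,\cG)=\bigoplus_\la\Hom(\cF,\tau_\la\cG).
\]
Its cohomology is a graded $O$-module. The ring $O_0=O^{\dT}$ acts on the
identity functor of $\cC$. It is a domain of dimension $2n-r$.

\section{Finiteness and duality}\label{s:fin}

We show that morphisms from our projective objects to $\Wh$ form finite
torsion-free $O_0$-modules.

\subsection{Finiteness}

\begin{prop}\label{p:fin}
Let $K'\in\Kir$ be constructible and bounded above, and suppose that
$\Hom(K',-)$ is t-exact on $\cC$. Then each map $K'\to\cF$ with
$\cF\in\cC^\hs$ factors through an $O_0$-constructible subobject of $\cF$.
\end{prop}
\begin{proof}
We work with coefficients in $O$. Fix an irreducible $V$ with regular highest
weight.

\emph{Step 1.} Let $\cG\to\wt\cF$ be a map with $\cG$ $O$-constructible. We
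claim that it factors through a map $u:\cG\to\cG'$ such that $\cG'$ is
$O$-constructible and the image of each ${}^pH^k(u)$ lies in $\cC$.

The functors $-\bt_O\cV$ and $H_V$ have left adjoints
$\pr_!(-\ot_O\cV^\vee)[2]$ and $H_V^L=\pr_!H_{V^*}[2]$. All four functors
preserve $O$-constructibility. By adjunction and Proposition
\ref{p:Stokes}(3), the map $H_V\cG\to H_V\wt\cF$ factors through
$\cG_1\bt_O\cV$, where $\cG_1=\pr_!(H_V\cG\ot_O\cV^\vee)[2]$. Let $\cG'$ be
the pushout of
\[
\cG\longleftarrow H_V^LH_V\cG\longrightarrow H_V^L(\cG_1\bt_O\cV).
\]
It maps to $\wt\cF$. By the triangle identity, $H_V(u)$ factors through
$\cG_1\bt_O\cV$.

Let $m\notin\Lambda$ be a generic point of a component of
$SS(\cG)\cup SS(\cG')$. The invariants of $\ph(x)/x$ are not all constant in
$x$. So there are a regular pair $(m,x)$ and an extremal weight $\mu$ with
$\xi_\mu\notin\Sigma$. The corresponding point is not in
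$SS(\cG_1\bt_O\cV)$. By Lemma \ref{l:Hecke}(2), $u$ induces zero on the
microstalk at $m$. Since microstalks are t-exact, the claim follows.

\emph{Step 2.} Suppose that $K'\to\wt\cF$ factors through an
$O$-constructible $\cG$ in perverse degrees $\le k$. This holds for some $k$,
with $\cG=K'\ot O$. Assume $k>0$, take $u$ as in Step 1, and let
$Q\in\cC^\hs$ be the image of ${}^pH^k(u)$. Then $u$ factors through an
object $\cG''$ that sits in a triangle
\[
{}^p\tau_{<k}\cG'\to\cG''\to Q[-k].
\]
The composite $K'\to Q[-k]$ vanishes by t-exactness. So our map factors
through ${}^p\tau_{<k}\cG'$, and we have lowered $k$.

When $k=0$, the image $Q_0$ of ${}^pH^0(\cG)\to\wt\cF$ is an
$O$-constructible subobject through which our map factors. It lies in $\cC$.
By t-exactness the map factors through $\cF'=Q_0\cap\cF$. The graded object
$O\cdot\cF'\subset Q_0$ is $O$-constructible, and its part of degree zero is
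$\cF'$. Hence $\cF'$ is $O_0$-constructible.
\end{proof}

\begin{cor}\label{c:fin}
The objects $\tau_\la\Wh\star\cL$, for $\cL\in\cH$, are $O_0$-constructible.
\end{cor}
\begin{proof}
The universal map $K[-n]\to\Wh$ factors through no proper subobject. So
$\Wh$ is $O_0$-constructible. Convolution preserves this property, and
$\tau_\la\Wh$ is a summand of some $\Wh\star Z_V$.
\end{proof}

\subsection{Duality at generic monodromy}

Call a point of $\Spec A=\dT$ \emph{generic} if no nonzero $\beta\in\XX$
takes the value $1$ on it.

\begin{lemma}\label{l:dual}
Let $\cF,\cG\in\cC$ be constructible, with $T$-monodromy supported at a
generic point. Then $\Hom(\cF,\cG)\cong\Hom(\cG,\cF)^*[r-2n]$.
\end{lemma}
\begin{proof}
Choose an ample $T$-linearized line bundle on $\Fl$. Twist it by a generic
rational character, so that semistable points are stable. The coroot lattice
has finitely many orbits on the components of $\Lambda$, and it translates
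their moment polytopes by a lattice of full rank. So these polytopes form a
locally finite family. It follows that $\Lambda^{ss}$ is of finite type and
that $\Lambda^{ss}/T$ is compact. It also follows that $\Lambda$ is an
increasing union of open sets, each made of finitely many Kempf--Ness strata
\cite{Ki}.

Each unstable stratum is the attracting set, for a nonzero cocharacter
$\beta$, of an open subset of $\Lambda^\beta$. A point of $\Lambda^\beta$
lifts to a $\beta$-fixed covector in a chart $S\times\CC$: use the map
$\Fl\to S$ near that point and the Higgs field $\psi_1dt$. By Lemma
\ref{l:hyp} and the contraction principle, $\muhom(\cF,\cG)$ has no
cohomology with support in the stratum. Theorem \ref{th:micro} now gives
\[
\Hom(\cF,\cG)=\Gamma(\Lambda^{ss},\muhom(\cF,\cG)).
\]
The same holds with $\cF$ and $\cG$ exchanged.

Choose $M^i$ containing $\Lambda^{ss}$. By \cite[Proposition 8.4.14]{KS},
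applied in a chart, the Verdier dual of $\muhom(\cG,\cF)$ on $M^i$ is
$\muhom(\cF,\cG)[2n]$. The subgroup $\RR_{>0}^r\subset T$ acts freely and
properly on $\Lambda^{ss}$ with compact quotient, and both sheaves are
constant on its orbits. So $\Gamma_c=\Gamma[-r]$ on them, and the lemma
follows.
\end{proof}

\begin{prop}\label{p:tf}
For tilting $\cT$, the complex $N_\cT=\gHom(\Wh\star\cT,\Wh)$ is a
torsion-free $O$-module in degree zero. Its graded pieces are finite over
$O_0$.
\end{prop}
\begin{proof}
A graded piece has the form $N=\Hom(P,\Wh)$, with $P=\tau_\la\Wh\star\cT$. It
is in degree zero by Lemma \ref{l:proj}. It is flat over $A$ by Proposition
\ref{p:Wh}. It equals $\omega(\tau_{-\la}\Wh\star\cT^\vee)$, so it is finite
over $O_0$ by Corollary \ref{c:fin}.

Let $Y\subset\Spec(O_0\ot A)$ be the closure of an associated point of $N$.
It is finite over $\Spec O_0$, and it dominates $\Spec A$ by flatness. Since
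$E$ is uncountable, $Y$ has a closed point $\mathfrak n$ over a generic point
of $\dT$. Choose $k$ generators of $\mathfrak n$. Let $\cF$ and $\cG$ be the
Koszul complexes of $P$ and $\Wh$ on these generators, placed in degrees
$[-k,0]$. By Corollary \ref{c:fin} they satisfy the hypotheses of Lemma
\ref{l:dual}.

The complex $\Hom(\cG,\cF)$ is in degrees $\le k$. So $\Hom(\cF,\cG)$ is in
degrees $\ge2n-r-k$. On the other hand, $\Hom(\cF,\cG)$ is the cohomological
Koszul complex of $N$ tensored with an exterior algebra in degrees $[-k,0]$.
Its lowest cohomology is in degree
$\operatorname{depth}_{\mathfrak n}N-k$. Hence
\[
\dim Y\ge\operatorname{depth}_{\mathfrak n}N\ge2n-r=\dim O_0 .
\]
So $N$ is torsion-free over $O_0$. Finally, every nonzero homogeneous element
of $O$ divides a nonzero element of $O_0$.
\end{proof}

\section{The equivalence}\label{s:equiv}

We compute the algebra $R=\gHom(\Wh,\Wh)$ and prove Theorem \ref{th:main}.

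\subsection{Endomorphisms of the Whittaker object}

Let $D(\mu)=\prod_{\alpha>0}\langle\alpha,\mu\rangle/\langle\alpha,\rho\rangle$
be Weyl's dimension polynomial. The object $J_{-\rho}\star\IC_{w_0}$ is a
shifted perverse sheaf. Let $L_0$ be the coherent complex that corresponds to
its image in $D^b({}^f\cP)$. The monodromy of $\IC_{w_0}\star Z_V$ is trivial
\cite{Ga1}, so $L_0$ is supported on $\cB^\vee$.

\begin{lemma}\label{l:num}
The object $\Wh\star L_0$ is a nonzero finite sum of shifts of the $\cF_\nu$,
and $\chi\,\gHom(\Wh,\Wh\star L_0\star J_\mu)=\pm D(\mu)$.
\end{lemma}
\begin{proof}
By Theorem \ref{th:micro} and (B1), any object $\cF\star\IC_{w_0}$ is a sum
of shifts of the $\cF_\nu$. Since $\tau_\la$ commutes with $\cH$, Proposition
\ref{p:Stokes}(2) gives $\tau_\la\cF_\nu\cong\cF_{\nu+\la}$.

Identify $K_0(\cH)$ with the group ring of the extended affine Weyl group by
$[j_{w!}]=w$. Then $[\IC_s]=s-1$ and $[J_\mu]=t^\mu$. Put
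$\varepsilon(\cL)=\chi\,\gHom(\Wh,\cF_0\star\cL)$. For a finite simple
reflection $s$ we have $[\cF_0\star\IC_s]=-2[\cF_0]$, and $\omega$ kills
$-\star\IC_s$. So $\varepsilon(sw)=-\varepsilon(w)$ and
$\varepsilon(ws)=\varepsilon(w)$. Thus $\varepsilon(t^\mu)$ is
$W$-anti-invariant in $\mu$. Proposition \ref{p:Stokes}(1) gives
\[
\sum_\nu\dim V_\nu\cdot\varepsilon(t^{\rho+\nu})=\dim V\cdot\varepsilon(t^\rho).
\]
By the Weyl character formula, the left side is $\varepsilon(t^{\la+\rho})$
when $V$ is irreducible of highest weight $\la$. Hence
$\varepsilon(t^\mu)=cD(\mu)$, where $c=\varepsilon(t^\rho)$, and $c$ divides
all values of $\varepsilon$.

Up to sign, $\chi\,\gHom(\Wh,-)$ is the sum of the coefficients of the
components $t^\la C_0$ in the characteristic cycle. By (B3) it takes the
value $1$ on an integral combination of the $\cF_\nu\star\cL$. So $c=\pm1$.

By adjunction, the multiplicity space of $\cF_\nu$ in
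$\Wh\star L_0=\Wh\star J_{-\rho}\star\IC_{w_0}$ is dual to
$\omega(\cF_\nu\star J_\rho)$, up to a fixed shift. These spaces are
finite-dimensional. Almost all of them vanish, since $\cF_0\star J_\rho$ has
compact singular support. Their total Euler characteristic is $\pm c$. So
the Euler characteristic in the statement is $\pm c^2D(\mu)$.
\end{proof}

\begin{prop}\label{p:R}
The map $O\to R$ is an isomorphism.
\end{prop}
\begin{proof}
Our constructions are compatible with external products. So $R$ is the tensor
product of the algebras of the simple factors, and we may assume that $G$ is
simple.

\emph{Rank at least two.} A point of $\cW_0$ has closed $\dT$-orbit and
finite stabilizer unless it lies in a proper parabolic subgroup
$P^\vee\supset\dT$. The locus $\cW_0\cap P^\vee$ has codimension
$\dim\dG/P^\vee\ge2$. Near any other point, after inverting an invariant
function, $O$ has homogeneous units in a set of degrees of finite index. So
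by Proposition \ref{p:tf}, each $N_\cT$ is torsion-free and is coherent
outside a subset of codimension two. Since $\cW_0$ is normal, $N_\cT$ is
finite over $O$.

The tilting objects generate $\QCoh(\wt\cW_0)$ and have no higher extensions.
So the functor $\cT\mapsto N_\cT$ is represented by a complex $\cR$ on
$\wt\cW_0$. It is coherent by the finiteness just proved. Resolving by
tilting objects and dualizing, we see that
$\gHom(\Wh,\Wh\star L)$ and $\Gamma(\wt\cW_0,\cR\ot L)$ have the same
cohomology for every $L$.

Let $\ell\in\ZZ$ be the alternating length of $L_0$ at the generic point of
$\cB^\vee$. By Riemann--Roch on $\cB^\vee$, the term of degree $n$ in the
polynomial $\chi(\cR\ot L_0(\mu))$ is
$\pm\operatorname{rk}(\cR)\,\ell\,D(\mu)$. Lemma \ref{l:num} gives
$\operatorname{rk}(\cR)\,\ell=\pm1$. So $R=\Gamma(\cR)$ is a finite
torsion-free $O$-algebra of rank one. Since $O$ is normal, $R=O$.

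\emph{Rank one.} Here $O=E[e,e',h,(1+h)^{-1}]/(ee'+h^2)$, where $e$ and $e'$
have degrees $\pm\alpha$ and $\alpha$ is the coroot. The fiber $\Lambda$
consists of two infinite chains of projective lines, and $t^\alpha$ moves
each by two steps. The object $\Wh$ is the universal local system on the open
orbit $Ty\subset\cY$, extended by zero. So $R_0=A=E[a^{\pm1}]$, and $R_\la=0$
unless $\la\in\ZZ\alpha$.

Apply Lemma \ref{l:Hecke}(2) to the standard representation, and let $x$ go
around $X$. The monodromy of the microstalk is a diagonal entry of $b_-$,
namely $(1+h)^{\pm1}$. By \eqref{eq:mod}, the corresponding point of
$\Lambda$ goes once around its $T$-orbit. So this monodromy is also a scalar
multiple of $a^{\pm1}$. Hence $R_0=O_0$. By Proposition \ref{p:tf}, each
$R_{k\alpha}$ is then free of rank one over $O_0$ and contains $O_{k\alpha}$.

Let $P_j$ corepresent the microstalk on the $j$-th line of the chain through
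$C_0$. These objects are translates of $\Wh$ under the $\tau_\la$ and the
element of length zero. Let $i<j<l$. The quotient of $P_l$ by the images of
all maps from $P_j$ is not supported on the $j$-th line. So it splits into a
left and a right part, and the left part vanishes. Thus the maps $P_i\to P_l$
are sums of maps through $P_j$, and likewise in the other direction. The
composites $P_j\to P_{j+1}\to P_j$ span a proper ideal of $O_0$, because a
translate of $\cF_0$ is supported on the $j$-th line alone. So
$R_{k\alpha}R_{-k\alpha}$ has colength at least $2|k|$ in $O_0$. It contains
$O_{k\alpha}O_{-k\alpha}=(h^{2|k|})$. This forces
$R_{\pm k\alpha}=O_{\pm k\alpha}$.
\end{proof}

\subsection{Full faithfulness}\label{ss:ff}

Let $L,L'\in D^b\Coh^{\dG}(\wt\cU)$. We have
$\Hom_{\wt\cU}(L,L')=\bigoplus_V\Hom^{\dG}(L,L'\ot V)\ot V^*$. Apply
$\Wh\star-$, use Proposition \ref{p:Stokes}(1), and pair $V$ with $V^*$. The
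resulting map is $E[\cU]$-linear. It therefore extends to a graded map on
cohomology, compatible with composition,
\begin{equation}\label{eq:alpha}
\Hom_{\wt\cW_0}(L,L')\to\gHom(\Wh\star L,\Wh\star L').
\end{equation}

\begin{prop}\label{p:ff}
The map \eqref{eq:alpha} is an isomorphism.
\end{prop}
\begin{proof}
By duality we may take $L'=\cO$, and by d\'evissage $L=\cT$ tilting. Let
$h\in E[\cU]$ vanish outside the regular orbit. Then $\cT$ is a vector bundle
on the affine variety $\{h\ne0\}$. So a power of $h$, as an endomorphism of
$\cT$, factors through a sum of copies of $\cO$. By Proposition \ref{p:R},
\eqref{eq:alpha} is an isomorphism after inverting $h$. Thus it is an
isomorphism outside codimension two. Its source is reflexive
(\S\ref{ss:AB}) and its target is torsion-free (Proposition \ref{p:tf}). So
it is an isomorphism.
\end{proof}

The objects $\cT\ot E(\la)$ are compact generators of
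$\QCoh^{\dT}(\wt\cW_0)$, with all morphisms in degree zero. By Proposition
\ref{p:ff} and Lemma \ref{l:proj}, Morita theory gives a fully faithful,
colimit-preserving functor
\[
\Xi:\QCoh^{\dT}(\wt\cW_0)\to\cC,\qquad
\Xi(L\ot E(\la))=\tau_\la\Wh\star L .
\]
Its image is stable under $\cH$, by the first assertion of Lemma
\ref{l:proj}.

\begin{lemma}\label{l:D}
The functor $\Xi$ maps $D^b\Coh^{\dT}_{\cB^\vee}(\wt\cW_0)$ onto $\cD_\psi$.
\end{lemma}
\begin{proof}
The support of $L_0$ is all of $\cB^\vee$, so its twists by line bundles and
characters generate the source as a thick subcategory. By Lemma \ref{l:num}
the image lies in $\cD_\psi$. Conversely, by the same lemma, $\cF_\nu\star\cL$
is a shifted summand of some
$\tau_\la\Wh\star(J_{-\rho}\star\IC_{w_0}\star\cL)$. For each perverse
cohomology sheaf $Q$ of the object in parentheses, the monodromy of
$Q\star Z_V$ is trivial, by centrality. So $Q$ corresponds to a coherent
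complex supported on $\cB^\vee$.
\end{proof}

\subsection{Generation}

\begin{prop}\label{p:gen}
The right orthogonal $\cC'$ of the image of $\Xi$ is zero.
\end{prop}
\begin{proof}
The subcategory $\cC'$ is stable under $\cH$. By Lemma \ref{l:proj} it is
also stable under truncations and subquotients. Suppose $\cC'\ne0$.

\emph{A constructible object.} Choose $\cF\in\cC'$ and an irreducible
component $Y$ of its support in $\cY$ so that the codimension of $Y$ is as
small as possible. Let $\pi_s$ be the $\PP^1$-fibration attached to an affine
simple reflection $s$. Suppose that $Y$ is not a union of fibers of $\pi_s$.
By minimality, $\pi_s$ is finite on the support of $\cF$ over the generic
point of $\pi_s(Y)$. Then the support of $\pi_s^*\pi_{s*}\cF\in\cC'$ contains
$\pi_s^{-1}\pi_s(Y)$, a contradiction. So $Y$ is a union of fibers for every
$s$, and hence is a connected component of $\cY$. Using an element of length
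zero, we may assume that $Y$ contains the open stratum $G/B$.

Replace $\cF$ by a perverse cohomology sheaf with nonzero generic stalk on
$G/B$. Apply Proposition \ref{p:fin} to the skyscraper at a generic point of
$G/B$, shifted by $[-n]$ and extended by zero. We get a nonzero
$O_0$-constructible subobject of $\cF$. Its reduction modulo a suitable
maximal ideal of $O_0$ is a nonzero constructible perverse object
$\cG\in\cC'$. In particular $CC(\cG)\ne0$.

\emph{Its characteristic cycle.} For a component $C$ of $\Lambda$, let $m_C$
be the coefficient of $C$ in the characteristic cycle. By Lemma \ref{l:D},
$K_0(\cD_\psi)=K^{\dT}(\cB^\vee)$. The formula
$\cF\mapsto\sum_\la m_C(\tau_\la\cF)e^{-\la}$ defines a $\ZZ[\XX]$-linear
functional on this module. Since $\dG$ is simply connected, the module is
spanned by line bundles and its Euler pairing is perfect \cite[\S1]{KL}. So on
$\cD_\psi$ we have an identity
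\[
m_C=\sum_{\la,\mu}a_{\la,\mu}\;\chi\,\omega(\tau_\la(-)\star J_\mu),
\]
with finitely many nonzero integers $a_{\la,\mu}$.

By (B2) and Proposition \ref{p:Stokes}(2), the right side is given on all
constructible objects of $\cC$ by one finite linear combination of the
$m_{C'}$. By (B3), the $m_{C'}$ are linearly independent on $\cD_\psi$. So
the identity holds for all constructible objects. Its right side vanishes on
$\cG$. Hence $CC(\cG)=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}\label{ss:red}

Let $G$ be adjoint. By Proposition \ref{p:gen}, $\Xi$ is an equivalence, and
Theorem \ref{th:micro} identifies $\cC$ with $\muSh_{\Fl_\psi}(M_\psi)$.
Property (1) is Proposition \ref{p:Stokes}(2). Property (2) is Lemma
\ref{l:D}. Property (3) holds because $\Xi(\cO)=\Wh$.

For general $G$, both sides are products over
$\pi_1(G)=\mathbb X^*(Z(\dG))$. Each connected component of $\cY$, with its
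torsor, is isomorphic to a component for the adjoint group of $G$. Each
central character block of $\QCoh^{\dT}(\wt\cW_0)$ is equivalent, by
restriction, to the corresponding block for the simply connected cover of
the derived group of $\dG$. These identifications respect translations and
the subcategories in (2). This proves the theorem. \qed

\appendix

\section{Hyperbolic localization and Stein vanishing}

We collect three facts about sheaves on manifolds.

\subsection{Hyperbolic localization}

The first is the theorem of Braden \cite{Br}, which we need without
constructibility. Let $\RR_{>0}$ act on $U\times V^+\times V^-$, trivially on
the manifold $U$, and linearly on $V^\pm$ with positive and negative weights.

\begin{lemma}\label{l:Braden}
For an equivariant sheaf $F$, the following two sheaves on $U$ are naturally
isomorphic. We denote them by $\hyp(F)$.
\begin{enumerate}
\item The $!$-restriction to $v^-=0$, followed by direct image along $V^+$.
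\item The $*$-restriction to $v^+=0$, followed by $!$-restriction to $v^-=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the contraction principle, the direct image in (1) is the $*$-restriction
to $v^+=0$. This gives a map from (1) to (2). It is an isomorphism if $F$ is
supported on $v^+=0$, so we may assume that $F$ vanishes there.

Let $D^\pm\subset V^\pm$ be closed balls. The flow that contracts $V^+$
retracts $D^+\times(D^-\setminus0)$ onto $D^+\times\partial D^-$. So (1) is
the direct image with compact supports from
$(D^+\setminus0)\times\operatorname{int}D^-$. This set is fibered by
half-open segments of orbits, on which $F$ is constant. Hence (1) vanishes.
\end{proof}

\begin{lemma}\label{l:hyp}
Let $\Gm$ act on a smooth variety $Z$. Let $F,F'$ be constructible and
monodromic, and suppose that $1$ is not an eigenvalue of the monodromy of
$F'$. Then the hyperbolic localization of $\muhom(F,F')$ on $T^*Z$ vanishes.
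\end{lemma}
\begin{proof}
The claim is local near a fixed point, so we may assume that the action is
linear. Monodromy is trivial on the fixed locus, so $\hyp(F')=0$. Hence
$\hyp(\mathbb DF\bt F')=0$. Along an invariant parameter, formula (1) commutes
with $*$-extension. Formula (2), whose last step is a $!$-pushforward by the
contraction principle, commutes with $*$-restriction. So $\hyp$ commutes with
specialization to the diagonal, as in \cite{Ri}. The Fourier--Sato transform
exchanges $*$-restriction to a subbundle with $!$-pushforward to the dual
quotient \cite[\S3.7]{KS}. So it commutes with $\hyp$ up to a shift.
\end{proof}

\subsection{Stein vanishing}

The next lemma is a microlocal form of \cite[Theorem 10.3.8]{KS}. The sheaf
in it need not be weakly constructible.

\begin{lemma}\label{l:Stein}
Let $Z$ be a complex manifold, $Y$ a Stein manifold, and
$\Omega\subset T^*Z\setminus Z$ an open $\CC^\times$-cone. Let
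$F\in\Sh(Z\times Y)$. Suppose that $SS(F)$ meets $\Omega\times T^*Y$ in a
closed complex Lagrangian submanifold $L$, with microstalks in degree zero.
Suppose that $SS(\pr_!F)\cap\Omega$ lies in a complex conic Lagrangian
$\Lambda'$. Then the microstalks of $\pr_!F$ along $\Lambda'$ are in degrees
$\ge0$.
\end{lemma}
\begin{proof}
Let $g$ be a transversal holomorphic test function at a generic point of
$\Lambda'$ over $z_0$, with $g(z_0)=0$. Put
$\Phi=\operatorname{Re}g+\eta|z-z_0|^2$, with $\eta>0$ small. Replace $Z$ by a
ball on which $d\Phi$ lies in $\Omega$ and meets $\Lambda'$ only over $z_0$.
Choose a compactly supported function $b\ge0$ that equals $1$ near $z_0$. For
$|u|\le\delta$, with $\delta$ small, the function $\Phi-ub$ has the same
properties and is strictly plurisubharmonic. By the microlocal Morse lemma,
the microstalk is
\[
\Gamma_c\bigl(\{-\delta b\le\Phi<\delta b\}\times Y,\,F\bigr).
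\]

Let $\varrho\ge1$ be a strictly plurisubharmonic exhaustion of $Y$. Choose
strictly plurisubharmonic functions $\Phi_k$ with
$\Phi+2^{-k}\varrho<\Phi_k<\Phi+2^{1-k}\varrho$. The open sets
$\{\Phi_k<ub\}$ increase to $\{\Phi<ub\}\times Y$. So the microstalk is the
filtered colimit of the complexes
$\Gamma_c(\{-\delta b\le\Phi_k<\delta b\},F)$. These regions are relatively
compact. They are swept out by the hypersurfaces $\Phi_k=ub$, whose conormal
vectors lie over $\Omega$.

Where $b=0$ we also have $db=0$, so all these hypersurfaces have the same
conormal there. By Sard's theorem it misses $L$ for generic $\Phi_k$. The
points where the conormals meet $L$ then lie in a compact subset of
$\{b>0\}$. For generic $\Phi_k$ they are transversal, and finite in number. By
the non-characteristic deformation lemma \cite[\S2.7]{KS}, our complex is an
iterated extension of the stalks of $\Gamma_{\{\Phi_k\le ub\}}F$ at these
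points.

By \cite[Proposition 7.5.3]{KS}, each such stalk is a microstalk of $F$
shifted by an inertia index. This index is monotone in the Hessian of
$\Phi_k-ub$. The stalk is in degree zero when the Hessian is pluriharmonic,
and its degree can only increase when a positive form is added. Since the
Levi form is positive, the degree is $\ge0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGKRRV} D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin,
N. Rozenblyum, Y. Varshavsky, The stack of local systems with restricted
variation and geometric Langlands theory with nilpotent singular support.
arXiv:2010.01906.

\bibitem{AB} S. Arkhipov, R. Bezrukavnikov, Perverse sheaves on affine flags
and Langlands dual group. Israel J. Math. 170 (2009), 135--183.

\bibitem{BDMN} G. Bellamy, C. Dodd, K. McGerty, T. Nevins, Categorical cell
decomposition of quantized symplectic algebraic varieties. arXiv:1311.6804.

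\bibitem{BBMY} R. Bezrukavnikov, P. Boixeda Alvarez, M. McBreen, Z. Yun,
Affine Springer fiber and the small quantum group. arXiv:2604.11966.

\bibitem{BK} R. Bezrukavnikov, M. Kapranov, Microlocal sheaves and quiver
varieties. Ann. Fac. Sci. Toulouse Math. 25 (2016), 473--516.

\bibitem{Br} T. Braden, Hyperbolic localization of intersection cohomology.
Transform. Groups 8 (2003), 209--216.

\bibitem{Ch} S.-F. Chiu, Nonsqueezing property of contact balls. Duke Math.
J. 166 (2017), 605--655.

\bibitem{FR} J. F\ae rgeman, S. Raskin, Non-vanishing of geometric Whittaker
coefficients for reductive groups. arXiv:2207.02955.

\bibitem{Ga1} D. Gaitsgory, Construction of central elements in the affine
Hecke algebra via nearby cycles. Invent. Math. 144 (2001), 253--280.

\bibitem{Ga2} D. Gaitsgory, Braiding compatibilities. Appendix to
R. Bezrukavnikov, On tensor categories attached to cells in affine Weyl
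groups. Adv. Stud. Pure Math. 40 (2004).

\bibitem{GR} D. Gaitsgory, S. Raskin, Proof of the geometric Langlands
conjecture V: the multiplicity one theorem. arXiv:2409.09856.

\bibitem{GMW} B. Gammage, M. McBreen, B. Webster, Homological mirror symmetry
for hypertoric varieties, II. Geom. Topol. 29 (2025), 3921--3993.

\bibitem{Gao} H. Gao, Radon transform for sheaves. arXiv:1712.06453.

\bibitem{GKS} S. Guillermou, M. Kashiwara, P. Schapira, Sheaf quantization of
Hamiltonian isotopies and applications to nondisplaceability problems. Duke
Math. J. 161 (2012), 201--245.

\bibitem{GS} S. Guillermou, P. Schapira, Microlocal theory of sheaves and
Tamarkin's non displaceability theorem. arXiv:1106.1576.

\bibitem{JY} X. Jin, Z. Yun, Mirror symmetry of the affine Toda systems.
arXiv:2605.21159.

\bibitem{KS} M. Kashiwara, P. Schapira, {\em Sheaves on manifolds}.
Grundlehren Math. Wiss. 292, Springer, 1990.

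\bibitem{KL} D. Kazhdan, G. Lusztig, Proof of the Deligne--Langlands
conjecture for Hecke algebras. Invent. Math. 87 (1987), 153--215.

\bibitem{Ki} F. Kirwan, {\em Cohomology of quotients in symplectic and
algebraic geometry}. Princeton University Press, 1984.

\bibitem{NS} D. Nadler, V. Shende, Invariance of microsheaves on stable Higgs
bundles. arXiv:2301.01342.

\bibitem{NT} D. Nadler, J. Taylor, The Whittaker functional is a shifted
microstalk. arXiv:2206.09216.

\bibitem{NY} D. Nadler, Z. Yun, Spectral action in Betti geometric Langlands.
arXiv:1611.04078.

\bibitem{Ri} T. Richarz, Spaces with $\Gm$-action, hyperbolic localization
and nearby cycles. J. Algebraic Geom. 28 (2019), 251--289.

\bibitem{RS} M. Robalo, P. Schapira, A lemma for microlocal sheaf theory in
the $\infty$-categorical setting. Publ. Res. Inst. Math. Sci. 54 (2018),
379--391.

\bibitem{Ta} D. Tamarkin, Microlocal condition for non-displaceability.
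arXiv:0809.1584.

\bibitem{Zh} B. Zhang, Non-linear microlocal cut-off functors.
arXiv:2406.02725.

\end{thebibliography}
\end{document}
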